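\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\def\C{\mathbf{C}}
\def\P{\mathbf{P}}
\def\dv{\operatorname{div}}
\def\ord{\operatorname{ord}}
\def\Rea{\operatorname{Re}}
\newcommand{\head}[1]{\par\vspace{.2in}\noindent{\bf #1}\par\nopagebreak\vspace{.1in}}
\newcommand{\stmt}[2]{\par\vspace{.1in}\noindent{\bf #1.} {\em #2}\par\vspace{.1in}}
\begin{document}
\title{The second main theorem for Brody curves in projective surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $f$ be a Zariski dense holomorphic curve in a smooth projective surface, with $\|f'\|=O(|z|^\sigma)$. We prove the second main theorem conjectured by Griffiths and Vojta, with counting functions truncated at level one, up to an error $o(r^{2\sigma+2})$. The surface and the simple normal crossing divisor are arbitrary. In particular, the Green--Griffiths conjecture holds on every surface of general or log general type for curves of the maximal growth $r^{2\sigma+2}$.

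MSC 32H30, 32Q45, 14J29.
\end{abstract}

\head{Introduction}

Throughout, $X\subset\P^n$ is a smooth projective surface with canonical bundle $K$ and hyperplane bundle $H$, and $D=\sum D_i$ is a simple normal crossing divisor, possibly empty. The derivative $\|f'\|$ of a curve $f:\C\to X$ is measured in the Fubini--Study metric. Its form $\omega$ is normalized by $f^*\omega=\pi^{-1}\|f'\|^2dA$, where $dA$ is area. Each line bundle $L$ carries a smooth metric with curvature form $\theta_L$, with $\theta_H=\omega$, and
$$T(r,f,L)=\int_\C\log^+\frac r{|z|}\,f^*\theta_L,\qquad T(r,f)=T(r,f,H).$$
We write $N(r,f,E)$ for the counting function of a divisor $E$, and $N_1(r,f,E)$ when multiplicities are ignored; see \cite{NW}.

The bound
\begin{equation}\label{cond}
\|f'(z)\|=O(|z|^\sigma),\qquad \sigma>-1,
\end{equation}
allows $T(r,f)$ to grow like $r^{2\sigma+2}$ and no faster. The case $\sigma=0$ is that of Brody curves. For $\sigma\ge0$, a curve in $\P^n$ that omits $n$ hyperplanes in general position grows only like $O(r^{\sigma+1})$, by the theorems of Clunie and Hayman \cite{CH}, Eremenko \cite{E}, and Barrett and Eremenko \cite{BE}. Da Costa and Duval \cite{CD} passed from omitted hyperplanes to counting functions: a Brody curve and $q$ hyperplanes in general position satisfy $(q-n+1)T\le\sum N+o(r^2)$.

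How an arbitrary divisor restricts growth is the subject of a conjecture of Griffiths and Vojta \cite{V}. It predicts that, for curves not contained in an algebraic set depending on $\epsilon$,
\begin{equation}\label{vojta}
T(r,f,K+D)\le\sum_iN_1(r,f,D_i)+\epsilon T(r,f)
\end{equation}
outside an exceptional set of $r$. This contains the conjecture of Green, Griffiths and Lang \cite{GG} that entire curves in $X\setminus D$ are algebraically degenerate when $K+D$ is big. We prove (\ref{vojta}) on all surfaces, with an error term measured by the derivative. Put
$$M_p(r)=\left(\frac1{\pi r^2}\int_{|z|<r}\|f'\|^p\,dA\right)^{1/p},\qquad M_\infty(r)=\max_{|z|\le r}\|f'(z)\|.$$

\stmt{Theorem}{Let $2<p\le\infty$ and $\epsilon>0$. There is an algebraic curve $Z\subset X$ such that every non-constant $f:\C\to X$ not contained in $Z$ satisfies, for all large $r$,
\begin{equation}\label{main}
T(r,f,K+D)\le\sum_iN_1(r,f,D_i)+\epsilon\,r^2M_p(r)^2.
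\end{equation}}

Under (\ref{cond}) we have $M_p(r)=O(r^\sigma)$ for $p$ close to $2$, and the first corollary follows.

\stmt{Corollary 1}{A Zariski dense curve with property (\ref{cond}) satisfies
$$T(r,f,K+D)\le\sum_iN_1(r,f,D_i)+o(r^{2\sigma+2}).$$
For $D\subset\P^2$ of degree $d$, the left side is $(d-3)T(r,f)$.}

If $K+D$ is big, a multiple of it is the sum of $H$ and an effective divisor. Then $T(r,f)\le C\,T(r,f,K+D)+O(1)$ for curves not contained in that divisor, which gives the second corollary.

\stmt{Corollary 2}{Let $K+D$ be big, $2<p\le\infty$ and $\epsilon>0$. The non-constant curves $f:\C\to X\setminus D$ with $\limsup T(r,f)/(r^2M_p(r)^2)\ge\epsilon$ lie in finitely many rational or elliptic curves. In particular, a curve in $X\setminus D$ with property (\ref{cond}) is either algebraically degenerate or has $T(r,f)=o(r^{2\sigma+2})$.}

Inequality (\ref{vojta}) is known for semi-abelian varieties \cite{NWY}. Versions with other constants are known for generic divisors of high degree \cite{HVX} and for three generic conics \cite{HHMX}. The Green--Griffiths--Lang conjecture is known for minimal surfaces of general type with $c_1^2>c_2$ \cite{McQ}. The recent hyperbolicity theorems of \cite{GHX} concern almost every hypersurface rather than a given one. Our theorem needs no assumption on Chern numbers, irregularity, degree or genericity.

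It does not settle either conjecture in full, because it gives no information when $T(r,f)=o(r^2M_p(r)^2)$. Since $r^2M_2(r)^2=r\,dT/dr$, the excluded endpoint $p=2$ would imply the degeneracy of all curves of finite lower order in a surface of general type.

The proof averages over the translates of $f$. (Invariant measures on Brody curves were studied by Tsukamoto \cite{Ts}.) A count of jet differentials, adapted from \cite{GG,Dem} to the root coordinates of orbifold theory \cite{CDR}, reduces the problem to solutions of an algebraic differential equation. The main work concerns these solutions. Recurrence produces an infinitesimal deformation of a typical solution. We show that this deformation has finite order, and deduce that the normal bundle cannot have negative mean degree. For the use of deformations of entire curves against positivity of $K$, compare \cite{DPP}.

\head{Preliminaries}

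We write $B(a,R)$ for a disc, $B_R=B(0,R)$, $\Lambda=K+D$ and $dd^c=(i/\pi)\partial\bar\partial$. Thus $dd^c\log\|s\|=\dv s-\theta_L$ for a meromorphic section $s$ of $L$. We omit $g^*$ before $\omega$ and $\theta_L$. For a curve $g$ not contained in $D$, put
$$\alpha_g=\sum_i(g^*D_i)_{\rm red}.$$
Fix a smooth radial function $0\le\chi\le1$, equal to $1$ on $B_1$ and supported in $B_2$. Put $\chi_R(z)=\chi(z/R)$ and $W_R(\zeta)=(1+|\zeta|/R)^{-7}$. In $\C^2$ we use the maximum norm.

Let $\mathcal H$ be the Polish space of all holomorphic maps $g:\C\to X$. A probability measure $\nu$ on $\mathcal H$ is {\em stationary} if it is invariant under translations of $\C$ and $\int\|g'(0)\|^2d\nu<\infty$. We shall meet measures $\mu_g$ on $\C$ that depend on $g$ equivariantly, such as $\theta_L$ and $\alpha_g$. For these we set
$$\nu[\mu]=\frac{\int\!\!\int\chi\,d\mu_g\,d\nu(g)}{\int\chi\,dA},\qquad
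\overline\mu(g)=\lim_{R\to\infty}\frac{\int\chi_R\,d\mu_g}{\int\chi_R\,dA}.$$
Suppose $\nu$ is stationary and $\mu$ is positive or has integrable variation. By Wiener's ergodic theorem, $\overline\mu$ exists almost everywhere and its integral is $\nu[\mu]$. In particular $T(r,g)=O(r^2)$ for almost all $g$.

A {\em jet differential} with values in $L$ is an $L$-valued expression which is locally a polynomial, with holomorphic coefficients, in the derivatives of the coordinates of a curve. Sections of $L$ are included.

\stmt{Lemma 1}{Let $\nu$ be stationary, and let $s$ be a quotient of two jet differentials, taking values in $L$. Then $\overline{\dv s(g)}=\overline\theta_L(g)$ for almost all $g$ along which neither of them vanishes identically.}

{\em Proof.} We may assume that $s$ is a jet differential. Put $u=\log\|s(g)\|$ and $u_R(z)=R^{-2}u(Rz)$. The value $u(z)$ is an almost surely finite function of the translate $g(z+\cdot)$. So by the ergodic theorem $u_R\to0$ in measure on bounded sets.

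By the lemma on the logarithmic derivative, the circular means of $u^+$ are $O(\log r)$. Hence $u_R^+\to0$ in $L^1_{\rm loc}$. The negative parts of $dd^cu_R$ have locally bounded mass. After adding their potentials we can apply the compactness theorem for subharmonic functions, and we get $u_R\to0$ in $L^1_{\rm loc}$. Therefore $\int\chi_R\,dd^cu=o(R^2)$, which is the assertion.
\vspace{.1in}

The next lemma is a quantitative form of the Hartogs--Rosenthal argument. It provides cut-off functions that are holomorphic, in the weak sense, on a given set of small area.

\stmt{Lemma 2}{Let $F\subset B_{2R}$ have area at most $\delta R^2$, where $\delta\le1$. There is a continuous function $\varphi$ on $\C$ whose distributional derivative $\varphi_{\bar z}$ vanishes outside $B_{2R}\setminus F$, and such that
$$|\varphi_{\bar z}|\le C_0/R,\qquad |\varphi-\chi_R|\le C_0\sqrt\delta\,W_R.$$
The constant $C_0$ is absolute.}

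{\em Proof.} Let $R=1$. The Gram matrix of $1,z,\dots,z^5$ in $L^2(B_2\setminus F)$ has a uniformly bounded inverse. So there is a polynomial $P$ of degree at most $5$, with coefficients $O(\delta)$, for which
$$b=\mathbf 1_F\,\chi_{\bar z}-\mathbf 1_{B_2\setminus F}\,\overline P$$
satisfies $\int z^kb\,dA=0$ for $0\le k\le5$. We have $\|b\|_\infty=O(1)$ and $\|b\|_1=O(\delta)$. The Cauchy transform $\psi$ of $b$ is therefore $O(\sqrt\delta)$ everywhere and $O(\delta|z|^{-7})$ for $|z|\ge4$. Take $\varphi=\chi-\psi$.

\stmt{Lemma 3}{Let $n$ be a positive measure on $\C$ or $\C^2$ whose mass $n(R)$ in $\{|\zeta|<R\}$ is $O(R^6)$, and let $b\le6$. If
$$n(R)\le CR^b+2^{-9}\int W_R\,dn\qquad(R\ge R_0),$$
then $n(R)\le2CR^b$ for $R\ge R_0$.}

{\em Proof.} Put $\kappa(R)=\sup_{r\ge R}n(r)/r^6$. Summation over dyadic shells gives $\int W_R\,dn\le2^8\kappa(R)R^6$. Hence $\kappa(R)\le CR^{b-6}+\kappa(R)/2$.
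\vspace{.1in}

Now let holomorphic maps $g_j$ converge to a non-constant map $g$. Near a point where $g'\ne0$, let $h=0$ be a reduced local equation of the corresponding branch of the image of $g$. Let $\rho$ be the section of $g^*K^{-1}=g^*\wedge^2TX$ whose contraction with $dh$ is $g'$. We call $s_j=h(g_j)\rho$ the {\em displacement} of $g_j$. Another choice of $h$ multiplies $s_j$ by a function tending to $1$.

The following lemma describes limits of displacements at the remaining points. It is an analytic relative of a theorem of Diaz and Harris \cite{DH} on equigeneric deformations.

\stmt{Lemma 4}{Let $g_j\to g$ near $0$, where $g$ is non-constant and not contained in $D$, and suppose that $\alpha_{g_j}\to\ell\delta_0$ there. Let $H_j$ be holomorphic near $0$, with $\Rea H_j/t_j\to-1$ uniformly for some $t_j\to+\infty$. If $e^{-H_j}s_j\to\tau$ locally uniformly in a punctured neighborhood of $0$, then $\tau$ is holomorphic at $0$ and
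$$\ord_0\tau\ge\ord_0g^*D-\ell.$$}

{\em Proof.} Take coordinates $x,y$ centered at $g(0)$ in which $D$ is a union of axes, possibly empty, and $x\circ g\not\equiv0$. Let $\xi=\log x$ if $\{x=0\}\subset D$, and $\xi=x$ otherwise. Define $\upsilon$ from $y$ in the same way. Then $\Omega=d\xi\wedge d\upsilon$ generates $\Lambda$. As $\ell\le\ord_0g^*D$, it suffices to show that $z^\ell\Omega(\tau)$ is holomorphic at $0$.

After changing $z$ and scaling $x$, we may assume that the hypotheses hold near the closed unit disc and that $x\circ g=z^m$. Compose $g_j$ with a conformal map of the unit disc onto $\{|x\circ g_j|<1\}$, chosen to tend to the identity. This preserves the hypotheses and makes $x\circ g_j$ a Blaschke product. Along a subsequence it has the form
$$x_a(z)=\prod_i\left(\frac{z-a_i}{1-a_i'z}\right)^{m_i},$$
with distinct $a_i$ and fixed $m_i$. If $\upsilon=\log y$, let $b_i$ be the distinct zeros of $y\circ g_j$, with fixed multiplicities $n_i$. Otherwise there are no $b_i$.

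Regard $a=(a_i,a_i',b_i)$ as independent complex parameters near $0$. The map $g_j$ corresponds to a value $a^j\to0$. Put $y_a=\prod(z-b_i)^{n_i}$. Let $q_a$ be the product of all factors $z-b_i$ and, if $\xi=\log x$, of all factors $z-a_i$. Its degree is $\ell$.

Near the circle $\gamma=\{|z|=1/2\}$, let $\phi_a$ be the branch of $x_a^{1/m}$ close to $z$, and put
$$\xi_a=\xi(g(\phi_a)),\qquad \upsilon_a=\upsilon(g(\phi_a))-\log y_a.$$
Then $\xi_a$ is $x_a$ or its logarithm, and $\upsilon_a$ is single-valued. The function $\upsilon(g_j)-\log y_{a^j}$ is holomorphic in the unit disc. Write it as $\upsilon_{a^j}+\beta_j$ near $\gamma$. By the definition of the displacement,
\begin{equation}\label{beta}
\beta_j\,\xi_{a^j}'=\pm(1+o(1))\,\Omega(s_j)\quad\mbox{on }\gamma.
\end{equation}

Consider $I_k(a)=\oint_\gamma h\,\upsilon_a\xi_a'\,dz$, where $h=z^kq_a$ and $k\ge0$. Since $h\xi_a'$ is holomorphic in the disc,
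$$I_k(0)=0,\qquad I_k(a^j)=-\oint_\gamma h\,\beta_j\,\xi'_{a^j}\,dz.$$
Let a dot denote differentiation in one parameter, and let $\{u,v\}=\dot uv'-u'\dot v$. Two functions of $\phi_a$ have zero bracket, so integration by parts gives
$$\dot I_k=\oint_\gamma\big(\upsilon_a\{h,\xi_a\}-h\{\log y_a,\xi_a\}\big)\,dz.$$
Both $\{h,\xi_a\}$ and $h\{\log y_a,\xi_a\}$ are holomorphic in the disc. For the first, note that $\{h,\log(z-a_i)\}=(\dot h+h'\dot a_i)/(z-a_i)$, and that $h(a_i)=0$ identically when $\xi=\log x$. In the second, the poles cancel against the factors of $q_a$. Consequently $\dot I_k(a^j)=-\oint\beta_j\{h,\xi_{a^j}\}\,dz$, and
$$|\nabla I_k(a^j)|\le C(k+1)2^{-k}\|\beta_j\|,\qquad \|\beta_j\|=\max_\gamma|\beta_j|.$$

The function $F=\sum_k(3/2)^{2k}|I_k|^2$ is real analytic near $0$ and vanishes at $0$. \L ojasiewicz's inequality \cite{L} gives $F^\vartheta\le C|\nabla F|$ near $0$, with $1/2<\vartheta<1$. As $|\nabla F(a^j)|\le CF(a^j)^{1/2}\|\beta_j\|$, we obtain $F(a^j)^{1/2}\le C\|\beta_j\|^{1+\delta}$ for some $\delta>0$. Expanding in a Taylor series, we find that every $\psi$ holomorphic in the unit disc satisfies
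$$\left|\oint_\gamma\psi\,q_{a^j}\beta_j\xi'_{a^j}\,dz\right|\le C\|\beta_j\|^{1+\delta}\max_{|z|\le3/4}|\psi|.$$
Take $\psi=z^ke^{-H_j}$. By (\ref{beta}), $\|\beta_j\|\le e^{-t_j(1+o(1))}$, so the right side tends to $0$. In the limit $\oint_\gamma z^{k+\ell}\Omega(\tau)\,dz=0$ for all $k\ge0$, which proves the lemma.

\head{Proof of the theorem}

We begin by constructing differential equations. A {\em logarithmic} jet differential is locally a polynomial in the derivatives $\xi^{(j)},\upsilon^{(j)}$, $j\ge1$, where $\xi,\upsilon$ are as in the last proof. The $j$-th derivative has weight $j$.

\stmt{Proposition 1}{For every $\epsilon>0$ there are integers $c>0$ and $0\le c'\le\epsilon c$, and a non-zero finite-dimensional space $\mathcal P$ of logarithmic jet differentials with values in $L=-c\Lambda+c'H$, with the following properties. If $P\in\mathcal P$, $g$ is not contained in $D$, and $P(g)\not\equiv0$, then
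\begin{equation}\label{pole}
\dv P(g)\ge-c\,\alpha_g-c'g^*D.
\end{equation}
If $\mathcal P$ vanishes along a germ, it vanishes along all its reparametrizations.}

{\em Proof.} Let $\mathcal E_w$ be the bundle of logarithmic jet differentials of weight $w$, and put $\mathcal V=\Omega^1_X(\log D)$. Under a change of coordinates the pair $(\xi^{(j)},\upsilon^{(j)})$ transforms like $(d\xi,d\upsilon)$, modulo polynomials in lower derivatives. This gives the usual filtration of $\mathcal E_w$, with quotients
$$G_l=\bigotimes_jS^{l_j}\mathcal V,\qquad \sum jl_j=w.$$
For a monomial, let $n_1$ and $n_2$ be its degrees in the derivatives of $\xi$ and of $\upsilon$.

Give each monomial a probability proportional to $e^{-tw}$, and let $t\to0$. The exponents are then independent geometric variables with ratios $e^{-jt}$. The mean of $n_i$ is
$$\sum_j(e^{jt}-1)^{-1}\asymp t^{-1}\log(1/t).$$
Its second and fourth cumulants are $O(\sum(jt)^{-2})$ and $O(\sum(jt)^{-4})$. Let $c$ be the integer part of the mean, and $c'=[\epsilon c]$. Then
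\begin{equation}\label{conc}
\|n_i-c\|_{L^4}=O(1/t)=o(c).
\end{equation}

We first count all sections. By the Clebsch--Gordan rule, $G_l\otimes L$ is a direct sum of bundles $S^a\mathcal V\otimes(b\Lambda+c'H)$, where $b=(n_1+n_2-a)/2-c$. On such a summand the weight $n_1-n_2$ takes the values $-a,-a+2,\dots,a$. Count the summands in proportion to their rank times $e^{-tw}$. Then (\ref{conc}) shows that $\kappa=1+a+|b|$ has mean square $o(c^2)$.

By Riemann--Roch, the Euler characteristic of a summand is
$$(a+1)\big(c'^2H^2/2+O(\kappa(\kappa+c'))\big).$$
Its $h^2$ is $O((a+1)\kappa^2)$. This follows from Serre duality and an injection of $\mathcal V^*$ into a sum of two copies of a multiple of $H$. The quantity $h^0-h^1$ is superadditive in exact sequences. So, with $\Xi=\sum_we^{-tw}\operatorname{rank}\mathcal E_w$,
\begin{equation}\label{count}
\Xi^{-1}\sum_we^{-tw}h^0(\mathcal E_w\otimes L)\ge c'^2H^2/2-o(c^2).
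\end{equation}

Next we impose conditions along $D$. Let $D_i=\{y=0\}$ locally, $m\ge1$, $u=y^{1/m}$ and $k_m=c+mc'$. We require that $u^{k_m}P$ have holomorphic coefficients in $(x,u)$, as a polynomial in the derivatives of $\xi$ and $u$. This condition does not depend on the coordinates.

We have $u^{(j)}/u=\upsilon^{(j)}/m+{}$(a polynomial in lower derivatives). So the monomials in $\xi^{(j)}$ and $u^{(j)}/u$ form a basis compatible with the filtration. In this basis, the condition says that each coefficient vanishes along $D_i$ to order at least $(n_2-k_m)/m$.

Filter the quotient of $\mathcal E_w$ by this subsheaf according to $l$, the power of $y$, and $n_2$. Each monomial contributes at most $(n_2-k_m)^+$ line bundles on $D_i$, of the form $(n_1\Lambda-sD_i)|_{D_i}$ with $0\le s\le n_2$. After twisting by $L$, each has $O(n_1+n_2+c)$ sections. Also
$$\sum_{m\ge1}(n_2-c-mc')^+\le(n_2-c)^2/c'.$$
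Hence imposing the conditions for all $i$ and $m$ lowers the left side of (\ref{count}) by at most a constant times the mean of $(n_1+n_2+c)(n_2-c)^2/c'$. By (\ref{conc}) this is $o(c^2)$. For small $t$, a non-zero section of some weight $w$ therefore satisfies all the conditions.

Let $\mathcal P$ be the span of all such sections of weight at most $w$. If $g$ meets $D_i$ with multiplicity $m$, then $u\circ g$ is holomorphic with a simple zero, so $P(g)$ has a pole of order at most $k_m$. At a crossing with multiplicities $m_1,m_2$, the coefficients of $u_1^{k_{m_1}}u_2^{k_{m_2}}P$ are holomorphic in $(u_1,u_2)$ outside the origin, and hence everywhere. This proves (\ref{pole}).

Finally, expand $P(g\circ\phi)$ in the derivatives of $\phi$. The coefficients are jet differentials of weight at most $w$ that satisfy the same conditions. This proves the last assertion.
\vspace{.1in}

Fix a stationary measure $\nu$. Call an irreducible algebraic curve {\em exceptional} if the non-constant maps into it have positive measure. There are at most countably many such curves. Call $g$ {\em ordinary} if it is non-constant and lies neither in $D$ nor in an exceptional curve. Any fixed algebraic curve contains only a null set of ordinary $g$. Our next aim is to prove
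\begin{equation}\label{goal}
\overline\theta_\Lambda(g)\le\overline\alpha(g)\quad\mbox{for almost all ordinary }g.
\end{equation}

From now on, $x,y$ are the affine coordinates of a finite linear projection $X\to\P^2$. They are local coordinates outside some algebraic curve $\Sigma\supset D$. Along a curve $g$ with $x\circ g$ non-constant, put $y_k=d^ky/dx^k$.

If some $P\in\mathcal P$ does not vanish along $g$, then Lemma 1 and (\ref{pole}) give, almost surely,
$$\overline\theta_\Lambda\le\overline\alpha+\epsilon(\overline\omega+\overline\theta_D).$$
So almost every ordinary $g$ violating (\ref{goal}) annihilates $\mathcal P$ for one of the values $\epsilon=1,1/2,1/3,\dots$ It still does so when parametrized by $x$. A general jet can be parametrized by $x$, so with this parameter some element of $\mathcal P$ becomes a non-zero polynomial in the $y_k$ over $\C(X)$. Taking its norm to $\C(x,y)$, we get a non-trivial polynomial equation
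\begin{equation}\label{ode}
Q(x,y_0,\dots,y_k)=0.
\end{equation}
If $x\circ g$ is constant, we interchange $x$ and $y$ and take $Q=y_1$.

If $S=\partial Q/\partial y_k$ vanishes identically along $g$, replace $Q$ by $S$, and repeat. Equations of order $0$ account only for a null set. So it is enough to prove (\ref{goal}) on each of countably many invariant sets $\mathcal H_Q$. Here $Q$ has order $k\ge1$, and $\mathcal H_Q$ consists of the ordinary curves not in $\Sigma$ for which $x\circ g$ is non-constant, (\ref{ode}) holds, and $S\not\equiv0$.

Fix $Q$. On $\mathcal H_Q$ the vector $Y=(y_0,\dots,y_k)$ satisfies a system
\begin{equation}\label{sys}
dY/dx=V(x,Y),
\end{equation}
where $V$ is rational with denominator $S$. Call $z$ {\em regular} for $g$ if $g(z)\notin\Sigma$ and $x'(z)S(z)\ne0$. The other points form a discrete set. Call $z$ {\em $M$-good} if $B(z,1/M)$ consists of regular points and
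$$|x|,\ \|Y\|,\ |x'|,\ |x'|^{-1},\ |S|^{-1}\le M$$
on this disc. By the ergodic theorem, for almost all $g$ the density of the $M$-good points tends to $1$ as $M\to\infty$.

Let $\delta_0>0$ be a small absolute constant, to be chosen in Proposition 3. By the last remark and Lusin's theorem, almost all of $\mathcal H_Q$ is covered by countably many compact subsets $\mathcal K$ with the following properties. The constants $C,M,R_0$ depend only on $\mathcal K$.

(a) $\int_{B_R}g^*\omega\le CR^2$ for $R\ge1$.

(b) For $R\ge R_0$, the points of $B_{2R}$ that are not $M$-good have area at most $\delta_0R^2$.

(c) The divisor $\alpha_g$ depends continuously on $g\in\mathcal K$ in the vague topology.

Fix $\mathcal K$, and fix $g$ in the support of $\nu|_{\mathcal K}$ for which $0$ is regular. Almost all $g\in\mathcal K$ qualify. Let $U$ be the set of regular points of $g$. Let $v=x'\,\partial_y\wedge\partial_x$, a meromorphic section of $g^*K^{-1}$.

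\stmt{Proposition 2}{There are curves $g_j\to g$ in $\mathcal K$, numbers $\epsilon_j\downarrow0$, and holomorphic maps $\phi_j\to{\rm id}$ on an exhaustion of $U$, such that $x_j\circ\phi_j=x$ and
\begin{equation}\label{lim}
(Y_j\circ\phi_j-Y)/\epsilon_j\to\dot Y=(\eta,d\eta/dx,\dots,d^k\eta/dx^k)
\end{equation}
locally uniformly in $U$. Here $x_j,Y_j$ refer to $g_j$. The vector $\dot Y$ is a non-zero solution of the linearization of (\ref{sys}). The function $\eta$ is meromorphic in $\C$, and
\begin{equation}\label{div}
\dv\eta+\dv v\ge g^*D-\alpha_g\ge0.
\end{equation}}

{\em Proof.} For $h$ close to $g$, the equation $x_h\circ\phi_h=x$ has a unique solution close to the identity on any given compact subset of $U$. Put $\epsilon(h)=\|Y_h(\phi_h(0))-Y(0)\|$.

Suppose that $\epsilon(h)=0$ on a neighborhood $\mathcal U$ of $g$ in $\mathcal K$. By uniqueness for (\ref{sys}), $h\circ\phi_h=g$ near $0$ for all $h\in\mathcal U$. We use an auxiliary polynomial, as in the Schneider--Lang method. For large $m$ there is a non-zero section $P$ of $mH$ such that $P(g)$ vanishes at $0$ to order at least $m^2/3$. If $P(g)\not\equiv0$, then every $P(h)$, $h\in\mathcal U$, has an isolated zero of this order in $B_1$. Lemma 1 then gives $\nu(\mathcal U)m^2\le Cm$, which is false for large $m$. So $P(g)\equiv0$. The Zariski closure of $g$ is then a curve containing all $h\in\mathcal U$. This curve is exceptional, a contradiction.

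Hence there are $g_j\to g$ in $\mathcal K$ with $\epsilon_j=\epsilon(g_j)\downarrow0$. The left side of (\ref{lim}) has norm $1$ at the origin. It satisfies a linear system whose coefficients converge, locally uniformly in $U$, to those of the linearization of (\ref{sys}). As $U$ is connected, a subsequence converges to a non-zero solution $\dot Y$.

The displacements of $g_j$ satisfy $s_j/\epsilon_j\to\eta v$ in $U$. At each point outside $U$, we apply Lemma 4 with $H_j=\log\epsilon_j$. By (c), the number $\ell$ is the mass of $\alpha_g$ at that point. This gives the remaining assertions.
\vspace{.1in}

A linear equation with meromorphic coefficients may have solutions of infinite order. To exclude this for $\eta$, we use the fact that the $g_j$ are entire curves of controlled growth.

\stmt{Proposition 3}{$T(r,\eta)=O(r^6)$.}

{\em Proof.} All constants $C$ in this proof are independent of $j$, and $R\ge1$.

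By (a), the canonical potential of genus $2$ of $g_j^*\omega$ provides a homogeneous representation $G_j$ of $g_j$ with $\log\|G_j\|\le C(1+|z|^3)$. Along a subsequence, $G_j$ converges to a representation of $g$. The components of $J_j=(1,Y_j)$ are fixed quotients of differential polynomials in $G_j$, and their denominators have non-zero limits. By Jensen's formula, $x_j$ takes each value at most $CR^3$ times in $B_R$, and the Fubini--Study area of $[J_j]:B_R\to\P^{k+1}$ is at most $CR^3$. The same holds for $x$ and $J=(1,Y)$.

Let $\Gamma$ be the normalization of the curve $\{(z,w):x(z)=x_j(w)\}\subset\C^2$. Let $\Gamma_R$ be its part over $B_R\times B_R$. Both projections of $\Gamma_R$ have at most $CR^3$ sheets. So the integrals over $\Gamma_R$ of
\begin{equation}\label{forms}
|dz|^2,\qquad|dw|^2,\qquad\frac{|dx|^2}{(1+|x|^2)^2},\qquad\theta=[J]^*\omega+[J_j]^*\omega
\end{equation}
are at most $CR^6$. On $\Gamma$ define, for $t\ge0$,
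$$\lambda=\log\frac{\|J(z)\|\,\|J_j(w)\|}{\|J(z)\wedge J_j(w)\|}\in[0,\infty],\qquad
\lambda_t=-\frac12\log(e^{-2\lambda}+e^{-2t}),$$
and put $n_t=\theta-dd^c\lambda_t$. The function $\lambda_t$ is smooth, and $-1\le\lambda_t\le t$. The form $n_t$ is non-negative, because it is the pull-back of the Fubini--Study form by the map
\begin{equation}\label{map}
[\,e^tJ\wedge J_j:J\otimes J_j\,].
\end{equation}
Integrate $dd^c\lambda_t$ and $dd^c(t+1-\lambda_t)^2$ against $\Psi_R=\chi_R(z)\chi_R(w)$. This gives
\begin{equation}\label{crude}
n_t(\Gamma_R)+\int_{\Gamma_R}|\partial\lambda_t|^2\le C(t)R^6.
\end{equation}
We shall bound $n_t(\Gamma_R)$ independently of $t$.

Consider a point of $\Gamma$ at which $z$ is $M$-good for $g$, or $w$ is $M$-good for $g_j$. Choose a large $t_0$, depending only on $Q$ and $M$. If $\lambda>t_0$, then $Y$ and $Y_j$ are close and lie in a region where $V$ is bounded and Lipschitz. By (\ref{sys}),
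$$\|d(Y_j-Y)\|\le C\|Y_j-Y\|\,|dx|,$$
and hence $|\partial\lambda_t|\le C|dx|$. If $\lambda\le t_0$, then $|\partial\lambda_t|\le|\partial\lambda|\le2|\partial\lambda_{t_0}|$. So at all such points, and for all $t$,
\begin{equation}\label{grad}
|\partial\lambda_t|\le C\frac{|dx|}{1+|x|^2}+2|\partial\lambda_{t_0}|.
\end{equation}

Let $R\ge R_0$. Apply Lemma 2 to the two sets in (b) that belong to $g$ and $g_j$. Let $\Phi=\varphi(z)\varphi_j(w)$ be the product of the resulting functions. Then
$$|\Phi-\Psi_R|\le C_1\sqrt{\delta_0}\,W_R,\qquad|\bar\partial\Phi|\le C_1R^{-1}W_R\,(|dz|+|dw|),$$
with an absolute constant $C_1$. Moreover, $\bar\partial\Phi$ vanishes outside the set where (\ref{grad}) holds. We choose $\delta_0$ so that $C_1\sqrt{\delta_0}\le2^{-9}$. Integration by parts gives
$$\int_\Gamma\Phi\,n_t=\int_\Gamma\Phi\,\theta-\frac i\pi\int_\Gamma\bar\partial\Phi\wedge\partial\lambda_t.$$
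To justify it, insert the factor $\Psi_{R'}$ and mollify $\varphi,\varphi_j$. By (\ref{crude}), the additional term is $O(R'^{-7-1+6})$ as $R'\to\infty$.

The right side is at most $CR^6$ in modulus, with $C$ independent of $t$. This follows from (\ref{grad}), the bounds for (\ref{forms}), estimate (\ref{crude}) with $t=t_0$, and the Schwarz inequality on dyadic shells. Therefore
$$n_t(\Gamma_R)\le CR^6+2^{-9}\int_\Gamma W_R\,n_t.$$
By Lemma 3, $n_t(\Gamma_R)\le2CR^6$ for all $R\ge R_0$, all $t$ and all $j$.

Now take $t=\log(1/\epsilon_j)$ and restrict (\ref{map}) to the graph of $\phi_j$. By (\ref{lim}), these maps converge in $U$ to $[J\wedge(0,\dot Y):J\otimes J]$. The limit is a holomorphic curve defined in all of $\C$, and by Fatou's lemma its area over $B_R$ is $O(R^6)$. Both $1$ and $\eta$ occur among its homogeneous coordinates, so $T(r,\eta)=O(r^6)$.

\stmt{Proposition 4}{Inequality (\ref{goal}) holds.}

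{\em Proof.} Let $n^+$ and $n^-$ be the divisors of zeros and poles of $\eta$. By (\ref{div}), $n^-$ is bounded by the divisor of zeros of $v$. Lemma 1 then gives $n^-(B_R)=O(R^2)$, for almost all $g$. By Proposition 3 and the Poisson--Jensen formula,
$$n^+(B_R)=O(R^6),\qquad\int_{B_R}|\eta'/\eta|\,dA=O(R^7).$$

Let $z_0$ be $M$-good, where $M$ is now arbitrary. On $B(z_0,1/M)$ the linearized system has bounded coefficients, so $|\eta|\le C_M\|\dot Y(z_0)\|$ there. By Cauchy's estimates, the maximum of $|\eta|$ on $B(z_0,1/(2M))$ is at least $\|\dot Y(z_0)\|/C_M$. By normality, the integral of $|\eta'/\eta|$ over this smaller disc is bounded in terms of $M$. So its integral over the $M$-good part of $B_{2R}$ is at most $C_MR^2$.

Given $\delta>0$, choose $M$ so that for large $R$ the remaining part of $B_{2R}$ has area at most $\delta R^2$. Let $\varphi$ be the function that Lemma 2 gives for this set. The growth estimates above justify integration by parts, and
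$$\left|\int\varphi\,d(n^+-n^-)\right|=\frac1\pi\left|\int\bar\partial\varphi\wedge\partial\log|\eta|\right|\le C_MR.$$
Consequently
$$\left|\int\chi_R\,d(n^+-n^-)\right|\le C_MR+C_0\sqrt\delta\int W_R\,d(n^++n^-).$$
With one small $\delta$, Lemma 3 yields $n^+(B_R)=O(R^2)$. The last integral is then $O(R^2)$, with a constant independent of $\delta$. Letting $\delta\to0$, we conclude that $\int\chi_R\,d(n^+-n^-)=o(R^2)$.

Now take densities in (\ref{div}). By Lemma 1, $\overline{\dv v}=-\overline\theta_K$ and $\overline{g^*D}=\overline\theta_D$. We get $-\overline\theta_K\ge\overline\theta_D-\overline\alpha$, which is (\ref{goal}).
\vspace{.1in}

Inequality (\ref{goal}) may fail on exceptional curves. The next proposition shows that this causes no loss when $\nu$ is a limit of curves that obey the first main theorem with respect to them.

\stmt{Proposition 5}{Let probability measures $\nu_j$ on $\mathcal H$ converge weakly to a stationary measure $\nu$. Suppose that for every algebraic curve $E$, the maps into $E$ form a $\nu_j$-null set for large $j$, and $\limsup\nu_j[g^*E]\le\nu[\theta_E]$. Then
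$$\nu[\theta_\Lambda]\le\liminf\nu_j[\alpha].$$}

{\em Proof.} Let $E$ be the union of finitely many exceptional curves not contained in $D$. To each $g$ we attach a divisor $\gamma_g$ such that
\begin{equation}\label{fatou}
\liminf\int\chi\,d(f_j^*E+\alpha_{f_j})\ge\int\chi\,d\gamma_g
\end{equation}
whenever $f_j\to g$ and $f_j$ is not contained in $E\cup D$. For constant $g$ put $\gamma_g=0$. For non-constant $g$ there are three cases.

Case 1: $g$ is not contained in $E\cup D$. Put $\gamma_g=g^*E+\alpha_g$. Then (\ref{fatou}) follows from Hurwitz's theorem.

Case 2: $g$ lies in $D_i$. Put $\gamma_g=g^*E+\sum_{l\ne i}(g^*D_l)_{\rm red}$. Again (\ref{fatou}) follows from Hurwitz's theorem. The derivative $g'$ is a section of $g^*TD_i=g^*(K+D_i)^{-1}$, and
$$\gamma_g\ge g^*E+g^*(D-D_i)-\dv g'.$$
By Lemma 1, $\overline\gamma\ge\overline\theta_E+\overline\theta_\Lambda$.

Case 3: $g$ lies in $E$. Let $h$ be a section defining $E$, with $\|h\|\le1$. Let $\rho$ be the meromorphic section of $g^*(K+E)^{-1}$ whose contraction with $dh$ is $g'$. In general affine coordinates it is $x'\,\partial_y\wedge\partial_x/h_y$, so Lemma 1 applies to it. Put $\gamma_g=g^*D-\dv\rho$. Then $\overline\gamma=\overline\theta_E+\overline\theta_\Lambda$.

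To check (\ref{fatou}) in this case, pass to a subsequence that attains the lower limit, which we may assume finite. Let $\chi(z_0)>0$. We may suppose that $f_j^*E\to b\delta_{z_0}$ and $\alpha_{f_j}\to\ell\delta_{z_0}$ near $z_0$. Write $h(f_j)=P_je^{H_j}$ there, with monic polynomials $P_j\to(z-z_0)^b$.

The non-negative functions $-\log\|h(f_j)\|$ tend to $+\infty$, and their Laplacians are locally bounded above, uniformly in $j$. Divide them by their means $t_j$ over $B_1$. A subsequence converges in $L^1_{\rm loc}(\C)$ to a non-negative superharmonic function in the plane, which must be the constant $1$. Hence $\Rea H_j/t_j\to-1$ uniformly near $z_0$. The displacement of $f_j$ is $h(f_j)\rho$, so Lemma 4 applies with $\tau=(z-z_0)^b\rho$. It gives
$$b+\ell\ge\ord_{z_0}g^*D-\ord_{z_0}\rho,$$
and (\ref{fatou}) follows.

Let $\mathcal R$ be the set of non-constant $g$ that lie in an exceptional curve not contained in $E\cup D$. In Case 1, Lemma 1 and Proposition 4 give $\overline\gamma\ge\overline\theta_E+\overline\theta_\Lambda$ outside $\mathcal R$, and $\overline\gamma\ge\overline\theta_E$ on $\mathcal R$. By Skorokhod's representation theorem, (\ref{fatou}) and Fatou's lemma,
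$$\liminf\nu_j[g^*E+\alpha]\ge\nu[\theta_E]+\nu[\theta_\Lambda]-C\int_{\mathcal R}\overline\omega\,d\nu.$$
The hypothesis lets us cancel the terms containing $E$. The last integral tends to $0$ as $E$ exhausts the exceptional curves. This proves the proposition.
\vspace{.1in}

We can now finish the proof. Let $f$ be non-constant and not contained in $D$, and suppose that (\ref{main}) fails along a sequence $r_j\to\infty$. Put
$$R_j=r_jM_p(r_j),\qquad F_j(z)=f(z/M_p(r_j)).$$
Since $p>2$, we have $R_j\to\infty$. The normalized $L^p$ norm of $\|F_j'\|$ on $B_{R_j}$ equals $1$. Let $\nu_j$ be the distribution of $F_j(a+\cdot)$, where $a$ has the probability density
$$\frac2{\pi(R_j-4)^2}\log^+\frac{R_j-4}{|a|}.$$

Fix $2<q<p$. By H\"older's inequality, $\int\|g'(0)\|^qd\nu_j\le C(p,q)$. The measures $\nu_j$ are asymptotically invariant under translations in total variation. By Morrey's inequality they are tight. So a subsequence converges to a stationary measure $\nu$, which satisfies the same moment bound. As $q>2$, uniform integrability gives, for every $L$,
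\begin{equation}\label{TT}
\nu[\theta_L]=\lim\frac{2\,T(r_j,f,L)}{\pi R_j^2}.
\end{equation}

For $R\ge12$, the convolution of $\log^+((R-4)/|z|)$ with $\chi/\int\chi\,dA$ is at most $\log^+(R/|z|)$. For $|z|\le R-6$ this holds by superharmonicity, and elsewhere because $(R-4)/(|z|-2)\le R/|z|$. So for every curve $E$ not containing $f$,
\begin{equation}\label{NN}
\nu_j[g^*E]\le\frac{2N(r_j,f,E)+O(\log R_j)}{\pi(R_j-4)^2}.
\end{equation}
The same inequality holds for $\nu_j[\alpha]$, with $\sum N_1(r_j,f,D_i)$ in place of $N$. The failure of (\ref{main}) now implies
\begin{equation}\label{fail}
\nu[\theta_\Lambda]\ge\limsup\nu_j[\alpha]+2\epsilon/\pi.
\end{equation}

If $f$ is Zariski dense, then (\ref{TT}), (\ref{NN}) and the first main theorem verify the hypothesis of Proposition 5. Its conclusion contradicts (\ref{fail}). So every $f$ that violates (\ref{main}) for arbitrarily large $r$ lies in an irreducible algebraic curve.

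Suppose that infinitely many distinct curves $E_k\not\subset D$ occur in this way. For each of them, condition the limit measure constructed above on the set of non-constant maps. By (\ref{fail}) and the moment bound, the probability of this set is bounded below independently of $k$. We obtain stationary measures $\nu^k$, carried by the non-constant maps into $E_k$, with uniformly bounded $q$-th moments. By (\ref{fail}) and the lower semicontinuity of $\alpha$,
$$\nu^k[\theta_\Lambda]\ge\nu^k[\alpha]+2\epsilon/\pi.$$
A subsequence converges to a stationary measure $\nu$, and $\nu^k[\theta_L]\to\nu[\theta_L]$ for every $L$. For a fixed curve $E$ and large $k$, Lemma 1 gives $\nu^k[g^*E]=\nu^k[\theta_E]$. Proposition 5 therefore applies, and we again have a contradiction.

Thus only finitely many curves $E_k$ occur. Any algebraic curve $Z$ containing them and $D$ has the property stated in the theorem.

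\end{document}
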